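# The phase transition of bootstrap percolation need not be sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a bootstrap percolation model on $\mathbb Z^2$ with an intermediate phase. On an interval of initial densities, every site is almost surely infected, but the infection time has infinite mean. This disproves the conjecture that $q_c=\tilde q_c$ for all update families, in every dimension $d\ge2$. It gives a kinetically constrained model that is ergodic but has no spectral gap on an interval of parameters. We also show that no algorithm approximates $q_c$ to within a certain absolute constant.

## 1. Introduction

An *update family* is a finite collection $\mathcal U$ of finite non-empty subsets of $\mathbb Z^d\setminus\{0\}$. Initially each site is infected independently with probability $q$, and is otherwise healthy. Infected sites stay infected. At each step, a site $x$ becomes infected if $x+U$ is entirely infected for some $U\in\mathcal U$. Let $\tau$ be the infection time of the origin, and set
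$$q_c=\inf\{q:\mathbb P_q(\tau<\infty)=1\},\qquad \tilde q_c=\inf\{q:\mathbb P_q(\tau>t)\text{ decays exponentially in }t\}.$$

The two-dimensional families with $q_c>0$ were characterised in [BSU, BBPS]. Hartarsky [H1] introduced $\tilde q_c$, by an equivalent definition, and built a general theory of these families around it. In particular, he proved the following for $d=2$ [H1, Theorems 3.5 and 3.7]:

- If $q<\tilde q_c$, then $\mathbb P_q(\tau>t)\ge c(q)/t$, and the kinetically constrained model (KCM) with the same update family has zero spectral gap.
- If $q>\tilde q_c$, then the gap is positive.

The KCM is ergodic as soon as $q>q_c$ [CMRT].

The main conjecture of [H1, Conjecture 8.1] is that the transition is always sharp, that is, $q_c=\tilde q_c$. It generalises a 1992 question of Schonmann [S] on nearest-neighbour rules. It is known for oriented percolation [M, AB], for the Spiral model [TB], and for two-dimensional families with $q_c=0$ [H1]. The most general result covers all families whose rules lie in a common open half-space [H2, Theorem 1.6]; see [Ch] for a recent application. We show that the conjecture is false.

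**Theorem 1.** *There is an absolute constant $\varepsilon>0$ with the following property. Let $p_0\in(0,1)$ and $q_\pm=1-p_0^{1\pm\varepsilon}$. In every dimension $d\ge2$ there is an update family such that, for all $q\in[q_-,q_+]$,*
$$\mathbb P_q(\tau<\infty)=1\qquad\text{and}\qquad \mathbb P_q(\tau>t)\ge t^{-1/\varepsilon}\ \text{ for all large }t.$$
*In particular, $q_c\le q_-<q_+\le\tilde q_c$.*

The quoted results of [H1, CMRT] immediately give the following.

**Corollary 2.** *For this family in $d=2$ and every $q\in(q_-,q_+)$, we have $q>q_c$ and $\mathbb E_q\tau=\infty$, and the KCM is ergodic with zero spectral gap.*

Whether $q_c>0$ is decidable in two dimensions [BSU, BBPS], in contrast with the non-monotone setting [STT]. The value of $q_c$ is a different matter.

**Theorem 3.** *There is an absolute constant $\delta>0$ such that no algorithm, given a two-dimensional update family, computes $q_c$ to within $\delta$.*

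An uncomputability result has been announced in [BBMS]. To my knowledge, it concerns the finite-size scaling of families with $q_c=0$.

Our families have very large range, and Schonmann's nearest-neighbour question is not addressed. It suffices to treat $d=2$, since a two-dimensional family acts independently on parallel planes of $\mathbb Z^d$.

### Idea of the construction

The long-lived healthy sites form nested networks. The network of level $k+1$ joins rare healthy patterns, called beacons, by long straight segments. The network of level $k$ survives only in thin tubes around these segments.

A union of long thin tubes can be well connected and still have tiny density. Both properties tolerate a change in the density of beacons by a small power of the tube length, so both can hold on an interval of $q$. Connectivity at all levels rules out exponential decay. Vanishing density implies that nothing survives forever.

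The difficulty is to enforce infinitely many levels with one finite monotone rule, when no healthy sites remain outside the networks. We describe the rule as a two-player game, refereed by a program that moves a token. At level $k$, the program checks that the token is in a tube and then simulates itself at level $k+1$. The extra memory needed is stored in the token's position across the tube.

Hierarchical self-simulation in the presence of sparse faults is due to Gács [G]. We also borrow from the fixed-point tilings with growing zoom factors of Durand, Romashchenko and Shen [DRS]. No theorem from those papers is used.

## 2. The random environment

Distances are in the supremum norm, and $B(x,r)$ is the closed ball in $\mathbb Z^2$. We write $\|u\|$ for the distance from $u\in\mathbb R^2$ to $\mathbb Z^2$.

### Scales

Let $M=100$ and $\lambda=2^{1/M}$. Let $A$ be a large absolute constant, a perfect square divisible by $20$, and let $\varepsilon=1/(4A)$. Put
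$$\ell_k=\lceil\lambda^k\rceil,\qquad \Lambda_k=2^{\ell_k},\qquad L_k=\Lambda_k^A,\qquad T_k=L_{k+1}/L_k,$$
$$\Gamma_k=\Lambda_k^{-100}L_k,\qquad R_k=\Lambda_k^{20}L_k,\qquad Q_k=\Lambda_k^{30}L_k,\qquad W_k=T_k^{4/5}L_k.$$
We use only levels $k\ge k_0$, where $k_0$ is large in terms of $A$ and $p_0$. The letter $C$ denotes absolute constants that do not depend on $A$.

**When the level $k$ is understood, we omit it from these scales and use a prime for level $k+1$.**

We have $T=\Lambda^{A(\lambda-1)+o(1)}$. Thus $T\le L^{1/100}$, while $T$ exceeds every power $\Lambda^C$ that occurs below. Also $\Lambda'\le\Lambda^{1.01}$ and $\Lambda'/\Lambda\to\infty$. The lengths are ordered as
$$\Lambda'^2\ll L\ll R\ll Q\ll W\ll\Gamma'\ll L',$$
with each ratio at least $\Lambda^{10}$.

### Beacons and faults

Fix $q\in[q_-,q_+]$, and let $\omega$ be the set of initially healthy sites. By induction on the index, we define sets of *beacons* $\Sigma_n^\pm$, *faults* $E_k^\pm$ and *failures* $F_k^\pm$. The sign $-$ will be used to prove survival, and the sign $+$ to prove infection.

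Put $j(n)=\lfloor n/M\rfloor-1$. Set $F_j^\pm=\varnothing$ for $j<k_0$, and
$$F^\pm_{n,k}=\bigcup_{j(n)\le j<k}F_j^\pm .$$

**Beacons.** An order $n\ge k_0$ is *primitive* if $j(n)<k_0$. In that case
$$\Sigma_n^\pm=\{z:z+ie_1\in\omega\text{ for }0\le i<r_n\},\qquad r_n=\left\lceil\frac{(2A-10)\lambda^n}{\log_2(1/p_0)}\right\rceil.$$
Otherwise let $j=j(n)$, and consider the two points $z'=z+20Q_je_1$ and $z'=z-20Q_je_1$.

- $z\in\Sigma_n^-$ if, for both points, $z'\in\Sigma^-_{n-M}$ and $B(z',5Q_j)$ misses $F^-_{j-1}$.
- $z\in\Sigma_n^+$ if, for both points, $B(z',5Q_j)$ meets $\Sigma^+_{n-M}\cup F^+_{j-1}$.

By induction, $\Sigma_n^-\subset\Sigma_n^+$.

**Faults.**

- $E_k^-$ consists of $F^-_{k,k}$ and all $x$ such that $B(x,L/\Lambda^2)$ misses $\Sigma_k^-$. For $k=k_0$, it also contains every $x$ such that $x+ie_2\notin\omega$ for all $0\le i<\Lambda$.
- $E_k^+$ consists of $F^+_{k,k}$ and all $z\in\Sigma_k^+$ for which some $z'\in\Sigma_k^+$ satisfies $\Lambda<|z-z'|\le8\Gamma$. For $k=k_0$, we also allow $|z-z'|\le\Lambda$ here, provided $z$ and $z'$ lie in different rows.

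**Failures.** $x\in F_k^\pm$ if $E_k^\pm\cap B(x,\Lambda^2Q)$ contains $\Lambda$ points at mutual distances greater than $L$.

We will repeatedly use the inclusions
$$F_k^\pm\cup F^\pm_{n,k}\subset E^\pm_{k+1}\ \ (n>k),\qquad F_k^\pm\cup F^\pm_{n,k}\subset F^\pm_{n,k+1}\ \ (n<M(k+2)).\tag{1}$$

If $x\notin F_k^\pm$, then $E_k^\pm\cap B(x,\Lambda^2Q)$ is covered by fewer than $\Lambda$ balls of radius $L$ centred in $E_k^\pm$. Consequently $E_k^\pm$ misses one of the annuli
$$\{y:50iQ\le|y-x|<50(i+1)Q\},\qquad 0\le i<2\Lambda.\tag{2}$$

**Lemma 4.** *For every $k\ge k_0$:*

(a) *The events $0\in\Sigma_k^\pm$, $0\in E_k^\pm$ and $0\in F_k^\pm$ depend only on the sites within radius $\Lambda/2$, $L/2$ and $2\Lambda^2Q$, respectively.*

(b) $\Lambda^9L^{-2}\le\mathbb P(0\in\Sigma_k^\pm)\le\Lambda^{11}L^{-2}$.

(c) $\mathbb P(0\in E_k^\pm)\le\Lambda^{-170}L^{-2}$ *and* $\mathbb P(0\in F_k^\pm)\le2^{-\Lambda}$.

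*Proof.* We use induction on the index. If $n$ is not primitive and $j=j(n)$, then $\ell_n\ge2^{j+1}$, whereas $\log_2Q_j=O(A\lambda^j)$. Hence
$$\Lambda_n\ge52Q_j.\tag{3}$$

(a) For primitive $n$, we have $r_n\le\min(\Lambda_n/2,Q_{k_0})$. For other $n$, we claim that the radius for $\Sigma_n^\pm$ is at most $26Q_j$, which suffices by (3). Inductively, the radii for $\Sigma^\pm_{n-M}$ and $F^\pm_{j-1}$ are at most $Q_j$. So the condition at each point $z'$ depends only on $B(z',6Q_j)$. This proves the claim, and shows that the two conditions are independent. The other radii follow from the definitions.

(b) Write $\rho_n^\pm=\mathbb P(0\in\Sigma_n^\pm)=2^{-\alpha_n^\pm\lambda^n}$. For primitive $n$, we have $|\alpha_n^\pm-(2A-10)|\le0.6$. For other $n$, independence gives
$$\rho_n^-\ge\left(\rho^-_{n-M}-121Q_j^2\,2^{-\Lambda_{j-1}}\right)^2,\qquad \rho_n^+\le\left(121Q_j^2\left(\rho^+_{n-M}+2^{-\Lambda_{j-1}}\right)\right)^2.$$
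The terms with $2^{-\Lambda_{j-1}}$ are negligible, because $\rho^\pm_{n-M}\ge2^{-CA2^j}$ and $\Lambda_{j-1}$ is doubly exponential in $j$. Since $\lambda^M=2$, we obtain
$$\alpha_n^-\le\alpha^-_{n-M}+C2^{-j},\qquad \alpha_n^+\ge\alpha^+_{n-M}-CA(\lambda/2)^j.$$
Summed over $j\ge k_0$, these errors are less than $0.1$. Together with $\rho_n^-\le\rho_n^+$, this proves (b).

(c) The set $F^\pm_{k,k}$ involves only levels $j\ge k/M-2$, so its density is at most $L^{-3}$.

The events that two given points are beacons are independent whenever such a pair would create a fault. These faults therefore have density at most
$$(17\Gamma)^2\Lambda^{22}L^{-4}=289\Lambda^{-178}L^{-2}.$$

The ball $B(0,L/\Lambda^2)$ contains $L^2/\Lambda^6$ points at mutual distances at least $2\Lambda$. It therefore misses $\Sigma_k^-$ with probability at most $e^{-\Lambda^3}$. An infected column of $\Lambda$ sites has probability $q^\Lambda$. This proves the bound for $E_k^\pm$.

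Finally, by independence and a union bound,
$$\mathbb P(0\in F_k^\pm)\le\left((3\Lambda^2Q)^2\Lambda^{-170}L^{-2}\right)^{\Lambda}\le2^{-\Lambda}.\qquad\blacksquare$$

## 3. Games

There are two players, Prover (he) and Refuter (she). A *program* is an alternating Turing machine [CKS]: each branching state belongs to one player, who chooses the next transition. The machine may accept or reject.

When run *at level $k$*, the machine receives $k$ and its own description as read-only input. It has two binary tapes:

- a *long tape* with $\frac12\log_2L$ cells;
- a *short tape* with $\sqrt A\,\ell$ cells.

It controls a token on $\mathbb Z^2$, whose location it cannot see. Call an order $n$ *available* at level $k$ if $k<n<M(k+1)$. The machine has three special instructions, with arguments written on the short tape.

- **Jump.** Prover moves the token by a vector of his choice from
$$J_k=\{v\in\mathbb Z^2:|v_1|\le L,\ |v_2|\le|v_1|/\Lambda\}.$$
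- **Digit.** The machine reads a specified binary digit of the last jump.
- **Query$(n,P,\phi)$.** This ends the play. Here $n$ is available, $P\in[\Lambda_n,L_n]$ is a power of two specified by its exponent, and $\phi\in(\Lambda^{-1}\mathbb Z/\mathbb Z)^2$. These arguments take at most $C\ell$ bits.

A query asserts that some nearby beacon of order $n$ has displacement approximately $P\phi$ from the token, modulo $P$. A machine that overruns a tape or issues a malformed instruction rejects.

A *position* $(x,y,c)$ consists of the token's previous location, its current location and the machine's configuration. Our initial configuration $c_0$ begins with a Jump. At a Jump instruction, $x$ is irrelevant and we omit it.

We use two winning conditions. Put $\eta_k=\sum_{j=k_0}^{k-1}10/\Lambda_j\le10^{-3}$.

**Refuter's game.** A query made at $y$ is *plausible* if $B(y,3Q)$ meets $F^+_{n,k}$, or contains some $z\in\Sigma_n^+$ with
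$$\|(z-y)/P-\phi\|\le\tfrac1{20}+\eta_k.$$
*Refuter wins* a play if it ends in rejection or an implausible query, and the token is never within $10L$ of $E_k^+$. She wins *from a position* if she can force this. Since branching is finite, she can then do so in a bounded number of steps.

**Prover's game.** For an available order $n$, a beacon $z\in\Sigma_n^-$ is *visible* from $y$ if
$$0<y_1-z_1\le Q,\qquad |y_2-z_2|\le(y_1-z_1)/\Lambda,\qquad B(y,3Q)\cap F^-_{n,k}=\varnothing.$$
A query made at $y$ is *certified* if some visible $z\in\Sigma_n^-$ satisfies
$$\|(z-y)/P-\phi\|\le\tfrac1{20}-\eta_k.$$

A *network* of level $k$ is a set $V\subset\Sigma_k^-$ such that:

- every point of $V$ is farther than $10L$ from $E_k^-$;
- for every $y\in V$ there is $y'\in V$ with $y'-y\in J_k$ and $y_1'>y_1$.

When playing on $V$, *Prover loses* if the token leaves $V$, the machine rejects, or an uncertified query is made. He *lasts $t$ jumps* from a position if he can avoid losing before the $(t+1)$st Jump instruction is reached. The network is *$t$-viable* if he lasts $t$ jumps from $(y,c_0)$ for every $y\in V$.

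## 4. The program

One program serves at all levels. We describe it at level $k$.

**Memory.** All numbers below have $O(A\ell)$ digits. Addition, multiplication, integer division and comparison can be performed in space logarithmic in the number of digits, given read-only access to those digits [HAB]. The same holds for any fixed composition of these operations. Such arithmetic therefore costs $k^{O(1)}=o(\ell)$ space, and we need only count stored variables.

No subroutine is recursive. At any time, a bounded number of variables have at most $C\ell$ bits, and these fit on the short tape. There are at most ten larger variables, each with at most $2\log_2T+C\ell$ bits, and these fit on the long tape. The larger variables are used only before the simulation of §4.4 starts, or during a Probe, which ends the play.

### 4.1. Moving while avoiding faults

**Stride$(s_1,s_2)$**, for signs $s_1,s_2$. Let the token be at $y$. Consider the $4\Lambda^2$ *routes* $[y,y+u^i]$, where
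$$u^i=\left(s_1R,\ s_2\frac{R}{2\Lambda}+i\Lambda^{11}L\right),\qquad 1\le i\le4\Lambda^2.$$
Divide them into $2\Lambda$ groups of $2\Lambda$ routes. Refuter chooses a group, and Prover chooses a route in that group.

Prover then makes $N=2\Lambda^{20}$ jumps. The machine adds them up, rounding each to $(L/\Lambda^{30})\mathbb Z^2$. After the $m$th jump, it rejects unless this sum is within $L$ of $mu^i/N$.

The token thus stays within $3L$ of the route. A stride that is not rejected moves it by $(s_1R,s_2R/(2\Lambda))$, up to an error of $R/\Lambda^6$.

**Walk$(w)$**, for $w\in L\mathbb Z^2$ with $|w|\le4Q'$. Make $m=1+\lceil\Lambda^2|w|/R\rceil$ strides. Maintain an estimate $\hat v$ of the total displacement by adding the jumps, each rounded to $2^{-s}L\mathbb Z^2$, where $s=\lceil\log_2(mN)\rceil$. The error in $\hat v$ is at most $L$. For the $i$th stride, use the signs of the coordinates of $iw/m-\hat v$.

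A stride changes each coordinate of $\hat v$, in the chosen direction, by between $R/(3\Lambda)$ and $1.1R$. The target $iw/m$ moves by at most $R/\Lambda^2$ per stride. By induction, $|iw/m-\hat v|\le1.1R$ after the $i$th stride. Hence the token is within $2R$ of $[y,y+w]$ between strides, and ends within $2R$ of $y+w$. If $|w|\le20R$, the walk uses only the short tape.

Call $y$ *$+$-safe* if it is farther than $\Lambda^{10}L$ from $E_k^+$. Call it *$-$-safe* if it lies in $\Sigma_k^-$ and is farther than $\Lambda^{10}L$ from $E_k^-$. A stride is *honest* if:

- it is not rejected and joins two $-$-safe points;
- it visits only points of $\Sigma_k^-$ farther than $10L$ from $E_k^-$;
- the token's first coordinate is strictly monotone along it.

Here and below, part $(+)$ of a lemma uses the hypotheses with sign $+$, and likewise for $(-)$.

**Lemma 5.** *Let the token start at a $\pm$-safe point $y$. For a stride, assume $y\notin F_k^\pm$. For Walk$(w)$, assume that no point of $F_k^\pm$ is within $2R$ of $[y,y+w]$.*

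$(+)$ *Refuter can keep the token farther than $10L$ from $E_k^+$ and ensure that, unless the machine rejects, it ends at a $+$-safe point.*

$(-)$ *Prover can make every stride honest.*

*Proof.* It suffices to consider one stride. Call a route *blocked* if it passes within $20L$ of $E_k^\pm$ or ends within $2\Lambda^{10}L$ of it. Cover $E_k^\pm\cap B(y,\Lambda^2Q)$ by fewer than $\Lambda$ balls $B(e,L)$ with $e\in E_k^\pm$.

Route endpoints are $\Lambda^{11}L$ apart, so each ball blocks at most one route at its end. Since $|e-y|>\Lambda^{10}L$, a route passing within $21L$ of $e$ does so at horizontal distance at least $\Lambda^{10}L/2$ from $y$. There the routes are at least $\Lambda L/2$ apart vertically, so at most one route does this. Thus fewer than $2\Lambda$ routes are blocked.

In case $(+)$, Refuter chooses a group with no blocked route.

In case $(-)$, Prover chooses an unblocked route in the given group. The points $y+mu^i/N$ are not faults, so he can choose a point of $\Sigma_k^-$ within $L/\Lambda^2$ of each. The resulting jumps equal $(s_1L/2,s_2L/(4\Lambda))$ up to an error of $3L/\Lambda^2$. They belong to $J_k$ and pass the machine's checks. ∎

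### 4.2. Testing a distant beacon

**Probe$(n,P,\phi,w)$**, for $k<n<M(k+2)$, with $P,\phi$ as in a query and $w$ as in a walk. After each jump $v$, the machine replaces $\phi$ by $\phi-v/P$, rounded with error at most $\Lambda^{-100}/T$. There are at most $\Lambda^{60}T$ jumps. So $\phi+(\text{token location})/P$ changes, modulo $\mathbb Z^2$, by at most $1/\Lambda$ in total.

First perform Walk$(w)$. Then there are two cases.

1. If $n$ is available at level $k$, perform Walk$(Qe_1/2)$, round $\phi$, and issue Query$(n,P,\phi)$.
2. Otherwise $j(n)=k$. Reject unless $\|\phi\|\le1/20$. Let Refuter choose a sign $s$, and perform Walk$((20s+\frac12)Qe_1)$. Issue a query of order $n-M$, with the other two arguments chosen by Prover.

**Lemma 6.** *Let the token start at a $\pm$-safe point $y$. Assume that no point of $F_k^\pm$ is within $30Q$ of $[y,y+w]$, and no point of $F^\pm_{n,k}$ is within $30Q$ of $y+w$.*

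$(+)$ *Refuter wins unless some $z\in\Sigma_n^+\cap B(y+w,4Q)$ satisfies*
$$\|(z-y)/P-\phi\|\le\tfrac1{20}+\eta_k+3/\Lambda.$$

$(-)$ *Suppose that some $z\in\Sigma_n^-\cap B(y+w,L)$ satisfies*
$$\|(z-y)/P-\phi\|\le\tfrac1{20}-\eta_k-3/\Lambda.$$
*Then Prover can reach a certified query by honest strides within $30Q$ of $[y,y+w]$.*

*Proof.* Lemma 5 applies to every walk.

In case 1, the query is made within $4R$ of $y+w+Qe_1/2$, and the total rounding error in $\phi$ is at most $2/\Lambda$. If the query is plausible, its witness is as in $(+)$. The beacon in $(-)$ is visible from the query location, since $R/Q=\Lambda^{-10}$, and it certifies the query.

In case 2, let $\tilde y$ be the location after the first walk. Note that $F^\pm_{n-M,k}=F^\pm_{k-1}$.

For $(+)$, if $\tilde y\notin\Sigma_n^+$, then for some sign $s$ the ball $B(\tilde y+20sQe_1,5Q)$ misses $\Sigma^+_{n-M}\cup F^+_{k-1}$. Choosing this sign makes the query implausible. If $\tilde y\in\Sigma_n^+$ and the test on $\phi$ passes, then $z=\tilde y$ is as in $(+)$.

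For $(-)$, we have $|z-\tilde y|/P\le3R/\Lambda_n\le1/\Lambda$ by (3), so the test on $\phi$ passes. By the definition of $\Sigma_n^-$, the beacon $z+20sQe_1$ is visible from the final location. Prover chooses query arguments matching it. ∎

### 4.3. Reading an exact position

The displacement to a beacon of order $k+1$ is too long to store. The machine instead stores its highest and lowest digits, and asks Prover for the others when it needs them.

Let $G=\Lambda'^2$. A *handle* is a pair $(a,g)\in\mathbb Z^2\times(\mathbb Z/G\mathbb Z)^2$ with $|a|\Gamma'\le3Q'$. It takes at most $C\ell$ bits. A vector $v$ *fits* the handle if
$$\big|\lfloor v/\Gamma'\rfloor-a\big|\le1\qquad\text{and}\qquad v\equiv g\pmod G.$$
With the token at $y$, the handle *points to* $Y$ if $Y-y$ fits. After every jump, the machine subtracts that jump from $g$.

**Read.** Prover spells out a vector $v$ in two's complement notation, digit by digit and both coordinates together. The machine retains only $\lfloor v/\Gamma'\rfloor$, the residue of $v$ modulo $G$, the last ten digits, and the digit it wants to learn.

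For each power of two $P\in[G,32\Gamma']$, there is a moment when the ten retained digits give a value $\phi$ with $\|\phi-v/P\|\le2^{-10}$. At that moment Refuter may *challenge*. Prover must then choose $w\in L\mathbb Z^2$ with $|w-\Gamma'a|\le3\Gamma'$, and the play ends with Probe$(k+1,P,\phi,w)$.

If there is no challenge, the machine rejects unless $v$ fits.

An *anchor* is a lattice point within $G/10$ of $\Sigma^+_{k+1}$.

**Lemma 7.** *Let the token be at a $\pm$-safe point $y$. Assume that no point of $F_k^\pm$ is within $L'/2$ of $[y,y+\Gamma'a]$, and no point of $E^\pm_{k+1}$ is within $L'/2$ of $y+\Gamma'a$.*

$(+)$ *The handle points to at most one anchor. Refuter wins unless it points to an anchor $Y$ and Prover spells $Y-y$.*

$(-)$ *If the handle points to $Y\in\Sigma^-_{k+1}$ and Prover spells $Y-y$, he can turn any challenge into a certified query, using honest strides within $31Q$ of $[y,Y]$.*

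*Proof.* By (1), Lemma 6 applies to every challenge. For $(-)$, Prover chooses $w$ within $L$ of $Y-y$.

For $(+)$, let $Z=\Sigma^+_{k+1}\cap B(y+\Gamma'a,4\Gamma')$. This set contains no fault, so its diameter is at most $\Lambda'$. Any anchor to which the handle points is within $G/10$ of $Z$. Two such anchors are less than $G$ apart and congruent modulo $G$, so they coincide.

Refuter challenges whenever no $z\in Z$ satisfies $\|(z-y)/P-\phi\|\le1/15$. She then wins by Lemma 6.

Suppose she never challenges and $v$ fits. Fix $z\in Z$ and put $\Delta=z-y-v$. Then $|\Delta|\le6\Gamma'$, and every tested $P$ satisfies
$$\|\Delta/P\|\le\tfrac1{15}+2^{-10}+\Lambda'/G\le\tfrac1{10}.$$
Thus $|\Delta|\le P/5$ implies $|\Delta|\le P/10$. Descending from $P=32\Gamma'$ to $P=G$ gives $|\Delta|\le G/10$. So $y+v$ is an anchor. ∎

By repeated Reads, the machine has read-only access to $Y-y$ and can do arithmetic with it. To *refresh* a handle, it performs a Read and replaces $a$ by $\lfloor v/\Gamma'\rfloor$. A refreshed handle keeps pointing to $Y$ while the token moves by at most $\Gamma'$.

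### 4.4. Self-simulation

Let $D=100R$. The next subroutine moves the token along one of many parallel lanes, spaced $D$ apart, without storing the lane number.

**Carry$(Z,Z')$.** Here $Z,Z'$ are points whose displacements from the token can be computed from handles. The line through them has slope at most $1$ in absolute value; it is taken horizontal if $Z=Z'$. The token starts within $3R$ of $Z+mDe_2$, for some integer $m$. Repeat the following, where $y$ is the token's current location.

1. If $|y_1-Z_1'|\le10R$, let $x=Z'+mDe_2$. Otherwise, let $x$ be the point of $[Z,Z']+mDe_2$ whose first coordinate is $10R$ closer to $Z_1'$ than $y_1$ is.
2. Walk by $x-y$, rounded to $L\mathbb Z^2$, and refresh the handles. Stop if $x$ was the endpoint.

After each walk, the token is within $3R$ of $[Z,Z']+mDe_2$. Its height above the line through $Z,Z'$ is therefore within $6R$ of $mD$. So the digits of $m$ can be recomputed whenever needed.

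Each walk has $|w|\le20R$, and each except the last makes horizontal progress at least $7R$. Thus Carry uses only the short tape, makes at least one jump, and ends within $3R$ of $Z'+mDe_2$.

**Encoding.** Write a configuration $c$ of level $k+1$ as a binary string listing its tapes, state and head positions, with $c_0$ represented by zeros. Its length is
$$\tfrac12\log_2L'+\sqrt A\,\ell'+o(\ell)\le\tfrac12\log_2L+\tfrac34\log_2T.$$
The first $\frac12\log_2L$ bits will be stored on the long tape. The remaining bits form an integer $m\in[0,T^{3/4})$.

A position of level $k$ *encodes* the position $(X,Y,c)$ of level $k+1$ if:

- the machine is about to begin a simulation cycle, defined next;
- it holds refreshed handles pointing to $X$ and $Y$;
- the long tape contains the first part of $c$;
- the token is within $3R$ of $Y+mDe_2$.

The machine can read any bit of $c$, since $m$ is the nearest integer to $(y_2-Y_2)/D$. It can also change any bit. To replace $m$ by $m\pm2^i$, it puts $h=\pm2^iD$ and performs
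$$\text{Carry}(Y,\,Y+(|h|,h)),\qquad\text{then}\qquad\text{Carry}(Y+(|h|,0),\,Y).$$

**Simulation cycle.** Using the description in its input, the machine performs one step of the game of level $k+1$, as follows.

- *Ordinary step.* Read the state and scanned symbols, let the appropriate player choose the transition, and update $c$. Accept or reject if the simulated machine does.
- *Digit.* Compute the required digit of $Y-X$ from the handles, and update $c$.
- *Jump.* Discard the handle for $X$. Prover supplies a handle with $|a|\Gamma'\le2L'$. Refresh it, and call its target $Y'$. Reject unless $Y'-Y\in J_{k+1}$. Perform Carry$(Y,Y')$, rename $(Y,Y')$ as $(X,Y)$, and update $c$.
- *Query$(n,P,\phi)$.* Compute $\tilde\phi=\phi+(Y-y)/P$ to within $1/\Lambda$. Prover chooses $w\in L\mathbb Z^2$ with $|w|\le2Q'$. End with Probe$(n,P,\tilde\phi,w)$.

The definition is not circular. We have specified a finite machine that interprets a description given as input, and we run it on its own description.

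### 4.5. The main routine

1. Make $N=2\Lambda^{20}$ jumps, without any checks.
2. Make at most $\Lambda^2W/R$ strides. Prover chooses their signs and when to stop.
3. Prover supplies a handle with $|a|\Gamma'\le2Q'$. Refresh it, and call its target $Y$.
4. Refuter may demand a *tube test*. Prover then chooses one of two options.
   - (a) He supplies a second handle as in step 3, with target $Y'$. Accept if the token is within $W$ of $[Y,Y']$, and reject otherwise.
   - (b) He chooses an order $n$ available at level $k+1$, and arguments $P,\phi,w$ with $|w|\le2Q'$. End with Probe$(n,P,\phi,w)$.
5. If no test is demanded, walk by $Y-y$, rounded to $L\mathbb Z^2$. The token is now within $3R$ of $Y$. Set $a=0$ in the handle, refresh and duplicate it, and erase the long tape. The position now encodes $(Y,Y,c_0)$. Run simulation cycles from here on.

## 5. Prover lasts a long time

**Lemma 8.** *For each $k\ge k_0$, with probability at least $1/2$ some network of level $k$ meets $B(0,L_k)$.*

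*Proof.* Put $u_\pm=(L/2,\pm L/(4\Lambda))$ and $x_{ij}=4\Lambda(iu_++ju_-)$ for integers $i,j\ge0$. Call $(i,j)$ open if no point of $E_k^-$ is within $11L$ of either segment $[x_{ij},x_{ij}+4\Lambda u_\pm]$.

By Lemma 4, the range of dependence of this process is bounded by an absolute constant, and each site is closed with probability at most $C\Lambda^{-169}$. By [LSS], it dominates an independent site percolation whose density tends to $1$ as $k_0\to\infty$. So with probability at least $1/2$, there is an infinite open oriented path from $(0,0)$.

Subdivide the corresponding segments into steps $u_\pm$. Choose a point of $\Sigma_k^-$ within $L/\Lambda^2$ of each subdivision point. These points form a network. ∎

**Proposition 9.** *If $V'$ is a $t$-viable network of level $k+1$, then there is a $t$-viable network $V$ of level $k$ such that every point of $V'$ is within $L'$ of $V$.*

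*Proof.* Let $K$ be the union of the following segments:

- $[Y,Y']$, for $Y,Y'\in V'$ with $Y'-Y\in J_{k+1}$;
- $[z,Y]$, for $Y\in V'$ and $z$ visible from $Y$ at level $k+1$.

By (1), no point of $F_k^-$ is within $2L'$ of $K$. Every point of $K$ starts an infinite rightward path in $K$, with slopes at most $1/\Lambda'$ in absolute value.

Call a $-$-safe point within $W$ of $K$ a *station*. Let $V$ be the set of all points visited by honest strides between stations.

*Claim.* From a station $y$ at distance $r$ from $K$, Prover can make an honest rightward stride ending within $\max(r-R/\Lambda^2,R)$ of $K$.

To see this, let $x\in K$ be nearest to $y$. Prover takes $s_1=+$ and lets $s_2$ be the sign of $x_2-y_2$. Move $x$ rightward along $K$, by horizontal distance $3R/2$ if $y_1\ge x_1$, and by $R/2$ otherwise. Its height changes by $o(R/\Lambda)$. After the stride, each coordinate of $y-x$ has moved towards, and possibly past, zero by an amount between $R/\Lambda^2$ and $R$. This proves the claim.

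It follows that every station lies in $V$ and has a right neighbour in $V$. Every other point of $V$ has a right neighbour on its own stride, since $J_k=-J_k$. So $V$ is a network.

For $Y\in V'$, one of the annuli (2) about $Y$ misses $E_k^-$. A point in the middle of that annulus has a beacon of $\Sigma_k^-$ within $L/\Lambda^2$. This beacon is a station within $L'$ of $Y$.

It remains to give Prover's strategy from a point of $V$. In step 1, he follows a stride to a station and then makes zero jumps. In step 2, he uses the claim to get within $R$ of one of the segments forming $K$. In step 3, he supplies a handle for an endpoint $Y\in V'$ of that segment. He answers a tube test using the other endpoint, with option (a) for a segment of the first kind and option (b) for one of the second kind.

In the simulation, he follows his strategy for lasting $t$ jumps on $V'$. He always spells true displacements and plays strides as in Lemma 5. At a simulated query, he chooses $w$ to lead to the certifying beacon.

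We check that these moves are possible within $V$. During the simulation, $[X,Y]\subset K$. Outside probes, the token stays within $DT^{3/4}+10R\le W/2$ of this segment, or of $[Y,Y']$ during a simulated jump. Each probe, and the walk in step 5, starts within $W/2$ of a segment of $K$ and aims at an endpoint of that segment. By convexity, it stays within $W/2+31Q\le W$ of $K$.

All handles point to elements of $V'$, which are farther than $10L'$ from $E^-_{k+1}$. Every other probed beacon is visible at level $k+1$. By (1), the hypotheses of parts $(-)$ of Lemmas 5–7 therefore hold. For a simulated query, we also use $\eta_{k+1}\ge\eta_k+4/\Lambda$.

Hence all strides are honest and join stations, and every probe ends in a certified query. Prover cannot lose before the simulated play reaches its $(t+1)$st Jump instruction. By then, more than $t$ jumps have been made at level $k$. ∎

## 6. Refuter wins in the end

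Call $x$ *regular* if $B(x,10Q_k)$ misses $E_k^+$ for all $k\ge k_0$. Call $x$ *$k$-covered* if at least one of the following holds:

- $x$ is within $3\Lambda^2W$ of a segment joining two points, possibly equal, of $\Sigma^+_{k+1}\cap B(x,5Q')$;
- $B(x,5Q')$ meets $\Sigma_n^+$ for some order $n$ available at level $k+1$.

**Lemma 10.** *Let $X,Y$ be anchors with $|X-Y|\le L'$. Suppose Refuter wins from $(X,Y,c)$ at level $k+1$. Then she wins at level $k$ from every position that encodes $(X,Y,c)$ and has the token at a $+$-safe point.*

*Proof.* We use induction on the number of steps she needs at level $k+1$. Since she wins there, $B(Y,10L')$ misses $E^+_{k+1}$, and hence misses $F_k^+$.

Lemmas 5 and 7 therefore apply throughout the next cycle, apart from the final probe of a simulated query. She can ensure that either she wins, or every Read returns the true displacement to the unique anchor of its handle and every walk ends safely. In the latter case the cycle is performed correctly. For steps other than queries, it rejects or ends by encoding a successor position. She copies her winning choices from level $k+1$, so the induction hypothesis applies.

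If the simulated step is a query, that query is implausible. Thus $B(Y,3Q')$ misses $F^+_{n,k+1}$, and Lemma 6 applies by (1). A beacon as in part $(+)$ of that lemma would lie in $B(Y,3Q')$ and satisfy
$$\|(z-Y)/P-\phi\|\le\tfrac1{20}+\eta_k+4/\Lambda\le\tfrac1{20}+\eta_{k+1}.$$
No such beacon exists, so she wins. ∎

**Proposition 11.** *Suppose $x$ is regular and, for some $k\ge k_0$, is not $k$-covered. Then Refuter wins at level $k_0$ from $(y,c_0)$ for every $y\in B(x,5Q_{k_0})$.*

*Proof.* Let $\mathcal S_k$ be the statement that she wins at level $k$ from $(y,c_0)$ for all $y\in B(x,5Q_k)$. It suffices to prove $\mathcal S_k$ assuming either that $x$ is not $k$-covered, or that $\mathcal S_{k+1}$ holds.

In step 1, the token moves by at most $2R$, so it stays $+$-safe by regularity. Everything before the simulation takes place within $B(x,5Q')$, and $B(x,10Q')$ misses $E^+_{k+1}$. By (1), Lemmas 5–7 apply. Unless she has already won, after step 3 the token is at a $+$-safe point within $2\Lambda^2W$ of $x$, and the handle points to an anchor $Y\in B(x,3Q')$.

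If $x$ is not $k$-covered, she demands the tube test. She wins option (a) by Lemma 7 and option (b) by Lemma 6. If instead $\mathcal S_{k+1}$ holds, she allows the simulation to begin and wins by Lemma 10. ∎

**Lemma 12.** *Almost surely:*

(a) *for every $x$, there is $k\ge k_0$ such that $x$ is not $k$-covered;*

(b) *every unbounded sequence in $\mathbb Z^2$ with steps of length at most $5Q_{k_0}$ contains a regular point.*

*Proof.* (a) Put $\rho=\Lambda'^{11}L'^{-2}$. Fix $u$ with $|u|\le10Q'$. There are at most $CQ'\Lambda^2W$ points $z$ for which $[z,z+u]$ passes within $3\Lambda^2W$ of $x$. By Lemma 4, both endpoints lie in $\Sigma^+_{k+1}$ with probability at most $\rho^2$ if $|u|>\Lambda'$, and at most $\rho$ otherwise. So the first way of being covered has probability at most
$$CQ'\Lambda^2W\left(Q'^2\rho^2+\Lambda'^2\rho\right)\le\Lambda^CW/L'=\Lambda^CT^{-1/5}.$$
The second way has probability at most
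$$CkQ'^2\Lambda_{k+2}^{11}L_{k+2}^{-2}\le\Lambda^CT^{-2}.$$
Both bounds tend to zero as $k\to\infty$, which proves (a).

(b) Call $x$ *$k$-regular* if $B(x,10Q_j)$ misses $E_j^+$ for all $j\ge k$. By Lemma 4 and the Borel–Cantelli lemma, $B(0,20Q_j)$ misses $E_j^+$ for all large $j$. So for all large $k$, the sequence contains a block of consecutive $k$-regular terms whose endpoints are at least $Q_k$ apart.

Suppose we have such a block for level $k+1$, with first term $x$. Then $x\notin F_k^+$ by (1), so one of the annuli (2) about $x$ misses $E_k^+$. The block crosses this annulus. It therefore has a sub-block contained in
$$\{y:(50i+11)Q\le|y-x|\le(50i+39)Q\}$$
with endpoints at least $Q$ apart. All terms of this sub-block are $k$-regular. Descending to $k=k_0$ proves (b). ∎

## 7. The update family

In this section, scales without an index refer to level $k_0$. Every order available at this level is primitive.

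Let $S$ be the set of configurations whose next instruction is Jump. Then $c_0\in S$, and $|S|\le L^{1/2}\Lambda^{2\sqrt A}\le\Gamma/\Lambda$. Choose disjoint vertical intervals $I_c\subset\{0\}\times[1,\Gamma]$, for $c\in S$, each with $\Lambda$ sites.

For a set $\xi\subset\mathbb Z^2$ of healthy sites, we make the following definitions.

- A *run starting at $y$* is a subset of $\xi$ of the form $\{y+ie_1:0\le i<r_{k_0}\}$.
- A pair $(y,c)\in\mathbb Z^2\times S$ is *on* if a run starts at $y$ and $\xi$ meets $y+I_c$.
- Query$(n,P,\phi)$ made at $y$ is *true* if some $z\in B(y,Q)$ satisfies $\|(z-y)/P-\phi\|\le1/20$ and $z+ie_1\in\xi$ for all $0\le i<r_n$.
- A pair $(y,c)$ is *supported* if Prover can play from $(y,c)$ so that there is no rejection and no false query before the following Jump instruction, and that instruction, if reached, is reached at a pair that is on.

A site $x$ *persists* in $\xi$ if both of the following hold:

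**(i)** Some pair $(y,c_0)$ with $y\in B(x,5Q)$ and $y_1>x_1$ is on.

**(ii)** Either $x$ lies in a run, or $x\in y+I_c$ for some pair $(y,c)$ that is on and supported.

Persistence is translation invariant and increasing in $\xi$, and it depends only on $\xi\cap B(x,7Q)$. Define
$$\mathcal U=\big\{U\subset B(0,7Q)\setminus\{0\}:\ 0\text{ does not persist in }\mathbb Z^2\setminus U\big\}.$$
The origin persists in $\mathbb Z^2$, so $\varnothing\notin\mathcal U$ and $\mathcal U$ is an update family. Its healthy sets satisfy
$$\xi_0=\omega,\qquad \xi_{s+1}=\{x\in\xi_s:x\text{ persists in }\xi_s\}.$$

**Lemma 13.** *If $V$ is a $t$-viable network of level $k_0$, then $V\subset\xi_t$.*

*Proof.* We prove two statements by induction on $s\le t$.

1. Every run of $\omega$ lying within $2Q$ of $V$ is contained in $\xi_s$.
2. If $y\in V$ and Prover lasts $s$ jumps from $(y,c)$, then $\omega\cap(y+I_c)\subset\xi_s$.

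Both are trivial for $s=0$. For $y\in V$, a run of $\omega$ starts at $y$, and $\omega$ meets every $y+I_c$ because $y$ is far from $E^-_{k_0}$. So statement 1 implies $V\subset\xi_s$, and together the statements imply that each pair in statement 2 is on in $\xi_s$.

Assume both statements for some $s<t$. Then $(y,c_0)$ is on in $\xi_s$ for all $y\in V$. If $x$ is within $2Q$ of $V$, following the network rightward gives a point $y\in V\cap B(x,5Q)$ with $y_1>x_1$. So (i) holds for every such $x$. This proves statement 1 for $s+1$.

Now suppose Prover lasts $s+1$ jumps from $(y,c)$. Under his strategy, any query made before the following Jump is certified. It is true in $\xi_s$ by statement 1, since the pattern of a primitive beacon is a union of runs and has length at most $Q$. If the following Jump is reached, it is at a pair $(y',c')$ with $y'\in V$ from which he lasts $s$ jumps. That pair is on. So $(y,c)$ is on and supported in $\xi_s$, which proves statement 2 for $s+1$. ∎

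Let $\xi_\infty=\bigcap_s\xi_s$. Since the rule has finite range, every site of $\xi_\infty$ persists in $\xi_\infty$.

**Lemma 14.** *If Refuter wins at level $k_0$ from $(y,c)$, where $c\in S$, then $(y,c)$ is not on in $\xi_\infty$.*

*Proof.* Take a counterexample from which she wins in the fewest steps. Her strategy forces a rejection, an implausible query, or a further Jump instruction from which she wins faster. An implausible query is false in $\xi_\infty\subset\omega$. A pair from which she wins faster is not on, by minimality. So $(y,c)$ is not supported.

Take $x\in\xi_\infty\cap(y+I_c)$. By (ii), either $x$ lies in a run, or $x\in y'+I_{c'}$ for a different pair $(y',c')$ that is on. In the second case, $y'$ is in the same column as $y$, and $y'\ne y$ because the intervals are disjoint.

In both cases, a run starts within distance $\Gamma$ of $y$ and in a different row. Since a run also starts at $y$, we have $y\in E^+_{k_0}$. But Refuter cannot win from a fault. ∎

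### Proof of Theorem 1

*Every site is infected.* Work on the almost sure event of Lemma 12, and suppose $\xi_\infty\ne\varnothing$. By (i), the set $\xi_\infty$ contains an infinite sequence with strictly increasing first coordinates and steps of length at most $5Q$.

This sequence contains a regular point $x$, and $x$ fails to be $k$-covered for some $k$. By Proposition 11 and Lemma 14, no pair $(y,c_0)$ with $y\in B(x,5Q)$ is on in $\xi_\infty$. This contradicts (i) at $x$. Hence $\mathbb P_q(\tau<\infty)=1$.

*The tail is heavy.* Every network of level $n$ is $\Lambda_n$-viable, because Prover can make zero jumps throughout step 1. By Lemma 8 and repeated use of Proposition 9, with probability at least $1/2$ some $\Lambda_n$-viable network of level $k_0$ meets $B(0,3L_n)$. Lemma 13 and translation invariance give
$$\mathbb P_q(\tau>\Lambda_n)\ge\frac1{2(7L_n)^2}=\frac{\Lambda_n^{-2A}}{98}.$$
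For $\Lambda_{n-1}<t\le\Lambda_n$, we have $\Lambda_n\le t^{1.01}$. Therefore $\mathbb P_q(\tau>t)\ge t^{-4A}=t^{-1/\varepsilon}$ for all large $t$. ∎

### Proof of Theorem 3

Take $p_0=1/2$. Given a Turing machine $\mathsf T$, insert one instruction after step 1 of the main routine: *accept if $\mathsf T$ halts on empty input within $k$ steps*.

If $k$ is at least the length of the description of $\mathsf T$, the extra space needed is $k^{O(1)}=o(\ell_k)$, uniformly in $\mathsf T$. We may therefore take $k_0$ to be the maximum of that length and an absolute constant. Whether a pair is supported is decided by a finite game. So the resulting family $\mathcal U_{\mathsf T}$ is computable from $\mathsf T$.

If $\mathsf T$ never halts, the proof of Theorem 1 is unchanged, and $q_c(\mathcal U_{\mathsf T})\le q_-$.

If $\mathsf T$ halts, let $n\ge k_0$ be the first level at which the new instruction accepts. Every network of level $n$ is then $t$-viable for all $t$, and Proposition 9 still applies at all lower levels. As above,
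$$\mathbb P_{q_+}(\tau>t)\ge\frac1{98L_n^2}\qquad\text{for all }t.$$
Hence $q_c(\mathcal U_{\mathsf T})\ge q_+$.

An algorithm approximating $q_c$ to within $\delta=(q_+-q_-)/3$ would therefore decide the halting problem. ∎
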